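\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newcommand{\A}{\mathcal A}

\title{Reed's Conjecture for dense graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reed's Conjecture of 1998 asserts that $\chi(G)\le\lceil\frac12(\Delta(G)+1+\omega(G))\rceil$ for every graph $G$. We prove it for all large dense graphs: for every $c>0$, it holds for every sufficiently large $n$-vertex graph of maximum degree at least $cn$. There is no error term and no restriction on the clique number. It follows that for every $a$, the conjecture holds for all but finitely many graphs of independence number at most $a$.

The main step is a stability theorem. If the chromatic number of a dense graph is close to Reed's bound, then the graph has an induced subgraph of independence number at most two whose minimum degree is close to $\Delta(G)$.
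\end{abstract}

\section{Introduction}

For a graph $G$, we write $\chi(G)$, $\chi_f(G)$, $\omega(G)$, $\alpha(G)$ and $\Delta(G)$ for its chromatic number, fractional chromatic number, clique number, independence number and maximum degree. We write $N[v]$ for the closed neighborhood of a vertex $v$. Every graph satisfies $\omega(G)\le\chi(G)\le\Delta(G)+1$, and Reed proposed that $\chi(G)$ lies in the lower half of this range.

\begin{conj}[Reed's Conjecture \cite{R98}]
Every graph $G$ satisfies
\[\chi(G)\le\left\lceil\tfrac12(\Delta(G)+1+\omega(G))\right\rceil.\]
\end{conj}

The fractional relaxation is true \cite[Chapter 21]{MR}. It strengthens Fajtlowicz's bound \cite{F78}, $\alpha(G)\ge 2|V(G)|/(\Delta(G)+1+\omega(G))$. For the chromatic number, much of the progress concerns bounds of the form $\lceil(1-\varepsilon)(\Delta(G)+1)+\varepsilon\omega(G)\rceil$. Reed \cite{R98} obtained some $\varepsilon>0$. For large maximum degree, $\varepsilon$ was raised to $\frac1{26}$ by Bonamy, Perrett, and Postle \cite{BPP}, to $\frac1{13}$ by Delcourt and Postle \cite{DP}, and to $0.119$ by Hurley, de Joannis de Verclos, and Kang \cite{HJK}. Kelly and Postle \cite{KP} proved a local bound of this kind for list-coloring.

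The exact conjecture is known in several special cases. Reed \cite{R98} proved it when $\Delta(G)$ is large and $\omega(G)/\Delta(G)$ is very close to one, and King and Reed \cite{KR} proved it for claw-free graphs. The results closest to ours are due to Rabern.

\begin{thm}[Rabern \cite{Ra08}]\label{rabern}
Reed's Conjecture holds for an $n$-vertex graph $G$ if $\Delta(G)\ge n-\sqrt{n+7}$, if $\chi(G)>\lceil n/2\rceil$, or if $\alpha(G)\le2$.
\end{thm}

Our main result replaces the first of these conditions by any linear lower bound.

\begin{thm}\label{main}
For every $c>0$ there exists $n_0$ such that every graph $G$ with $n\ge n_0$ vertices and $\Delta(G)\ge cn$ satisfies
\[\chi(G)\le\left\lceil\tfrac12(\Delta(G)+1+\omega(G))\right\rceil.\]
\end{thm}

Replacing each vertex of a $5$-cycle by a clique of size $t$ gives a graph with $\Delta+1=3t$, $\omega=2t$ and $\chi=\lceil5t/2\rceil$. Thus Theorem~\ref{main} is tight, including the rounding. We do not prove the conjecture for graphs with $\Delta(G)=o(n)$, and our proof, which uses compactness, gives no explicit value of $n_0$.

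\subsection{Bounded Independence Number}

Since $\Delta(G)+1\ge\chi(G)\ge n/\alpha(G)$, Theorem~\ref{main} also extends the other two parts of Theorem~\ref{rabern} for large graphs. It covers all large graphs with $\chi(G)\ge cn$, and it has the following consequence, which to our knowledge was open already for $a=3$.

\begin{cor}
For every $a$, Reed's Conjecture holds for all but finitely many graphs of independence number at most $a$.
\end{cor}

\subsection{Stability}

We also show that a dense graph comes close to Reed's bound for only one reason.

\begin{thm}\label{stability}
For all $c,\eta>0$ there exist $\varepsilon>0$ and $n_0$ such that the following holds. If $G$ has $n\ge n_0$ vertices, $\Delta(G)\ge cn$, and
\[\chi(G)\ge\tfrac12(1-\varepsilon)(\Delta(G)+1+\omega(G)),\]
then $G$ has a nonempty induced subgraph with independence number at most two and minimum degree at least $\Delta(G)-\eta n$.
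\end{thm}

\section{Overview of the Proof of Theorem~\ref{main} and Outline of the Paper}

We work with a sequence of graphs. Fix $c>0$. From now on, $G=G_n$ has at most $n$ vertices, and $\omega=\omega_n$ and $D=D_n$ are positive integers such that
\[cn\le D\le n,\qquad \omega(G)\le\omega\le D,\qquad |N[v]|\le D\ \text{ for all }v.\]
We let $k=\lceil(D+\omega)/2\rceil$. All limits and asymptotic notation refer to $n\to\infty$ along a fixed nonprincipal ultrafilter.

\begin{define}
A \emph{cluster} is a set $X\subseteq V(G)$ such that $\alpha(G[X])\le2$, every vertex of $X$ has at least $D-o(n)$ neighbors in $X$, and one of the following holds.
\begin{itemize}
\item[(I)] $|X|=D+o(n)$, and $X$ is the disjoint union of a clique $K$ and a set $Q$ complete to $K$ with $\omega(G[Q])=o(n)$.
\item[(II)] $|X|=D+\omega+o(n)$, and both $\omega$ and $D-\omega$ are $\Omega(n)$.
\end{itemize}
\end{define}

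The proof has three parts. We show that a graph with no cluster has $\chi_f\le(1-\varepsilon)k$. We then convert this fractional saving into a saving in the chromatic number. Finally, we use the spare colors to reduce the problem to coloring each cluster with exactly $k$ colors, which is a matching problem in the complement.

For the second part, we remove a few random color classes of a fractional coloring. This lowers the degrees faster than it uses colors. We would like it to lower the clique number in proportion, but it need not: if the complement of a graph is a perfect matching, then deleting a small random set barely changes its clique number. We show that the non-edges responsible for such a failure can be used to color one more vertex.

Several ingredients have precedents. The counting of vertices with one neighbor in an independent set is Fajtlowicz's \cite{F78}, and it also underlies the fractional bound in \cite{MR}. Moving an uncolored vertex to a neighbor whose color is unique in its neighborhood is a classical device; see for example \cite{Ra07}. Treating dense sets separately through matchings in the complement goes back to \cite{R98}, and such matchings are central in \cite{DP,KP}. Packing independent triples before taking the matching is used in \cite{Ra08}.

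\subsection{Measure}

We often pass to the ultraproduct of the sequence. A sequence of vertex sets defines an \emph{internal} set, and normalized counting measure extends from internal sets to the Loeb measure $\mu$; see \cite{ES}. The same applies to tuples of vertices and to finite probability spaces. We use three standard facts.
\begin{itemize}
\item Fubini's Theorem holds.
\item Measurable sets are approximated from within by internal sets.
\item A countable intersection of internal sets contains an internal set of the same measure.
\end{itemize}
When discussing measures, we write $D$ and $\omega$ for the correspondingly normalized limits. We say \emph{typical} for ``outside a suitable null set.'' Adjacency in the ultraproduct is exact. Thus a set of measure greater than $\omega$ contains a non-edge, even if its non-edges form a null set of pairs.

\subsection{Outline of the Paper}

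In Section~\ref{structure} we prove the fractional stability theorem, Theorem~\ref{fractional}. In Section~\ref{rounding section} we prove Theorem~\ref{rounding}, which passes from $\chi_f$ to $\chi$. In Section~\ref{cluster section} we color clusters. We prove Theorems~\ref{main} and \ref{stability} in Section~\ref{final section}.

\section{Structure}\label{structure}

The main result of this section is the following.

\begin{thm}\label{fractional}
If $\chi_f(G)\ge(1-o(1))k$, then $G$ has a cluster.
\end{thm}

In this section $\mu(A)=\lim|A|/\chi_f(G)$, so $\mu$ is finite, $D>0$ and $D+\omega\le2$. Given an independent set $I$, we call its vertices \emph{tokens}, and the \emph{tokens of $v$} are those in $N[v]$. For a token $x$, let $P(x)$ be the set of vertices whose only token is $x$.

\subsection{Equality in Fajtlowicz's Bound}

We first treat the unweighted case.

\begin{lemma}\label{regular}
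Let $W$ be an internal set of positive measure such that $\mu(N[v]\cap W)=D$ for all $v\in W$. If $r=\alpha(G[W])$ is finite and $2\mu(W)=r(D+\omega)$, then $W$ contains a cluster.
\end{lemma}

\begin{proof}
We work in $G[W]$. For any independent set $I$ of size $r$, every vertex has a token and every $P(x)$ is a clique. Hence
\[2\mu(W)\le\sum_{x\in I}\bigl(\mu(N[x])+\mu(P(x))\bigr)\le r(D+\omega).\]
Equality holds, so for \emph{every} such $I$,
\begin{equation}\label{tight}
\text{almost every vertex has at most two tokens, and $\mu(P(x))=\omega$ for all $x\in I$.}
\end{equation}
For tokens $a,b$, let $B_{ab}$ be the set of vertices whose tokens are exactly $a$ and $b$. Let $\beta_{ab}=\mu(B_{ab})$ and $R_{ab}=P(a)\cup P(b)\cup B_{ab}$. Then $R_{ab}$ has independence number two, and $D=\omega+\sum_{b\ne a}\beta_{ab}$.

Fix $I$, and join tokens $a,b$ when $\beta_{ab}>0$. If a token $a$ is isolated, then $P(a)$ is a clique of measure $D$, which is a cluster of type (I). If a component is a single edge $ab$, then $\mu(R_{ab})=D+\omega$. The non-neighbors of a vertex in $R_{ab}$ form a clique, so $R_{ab}$ is a cluster, of type (I) if $\omega=0$ and of type (II) otherwise. We may therefore assume that $\beta_{ab},\beta_{bc}>0$ for distinct tokens $a,b,c$, and we derive a contradiction.

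\medskip\noindent\emph{Case 1: $\omega=0$.} By \eqref{tight}, almost every vertex has exactly two tokens, in every independent $r$-set. Any non-edge $pp'$ in $B_{xy}$ can replace the tokens $x,y$. So almost every vertex with exactly one token in $\{x,y\}$ is adjacent to exactly one of $p,p'$, and almost every vertex with no token in $\{x,y\}$ is adjacent to neither. A maximal family of disjoint non-edges covers almost all of $B_{xy}$. By Fubini's Theorem, almost every vertex with exactly one token in $\{x,y\}$ is adjacent to exactly half of $B_{xy}$.

Since $D>\beta_{bc}$, there is a token $d\ne b$ with $\beta_{cd}>0$. A typical $v\in B_{bc}$ is adjacent to half of $B_{ab}$ and to half of $B_{cd}$. Choose a non-edge $pp'$ in $B_{ab}\setminus N(v)$, and replace $a,b,c$ by $p,p',v$. Almost every vertex of $B_{cd}$ now has exactly one token other than $v$: it is $d$ if $d\neq a$, and one of $p,p'$ if $d=a$. So $v$ is adjacent to almost all of $B_{cd}$, a contradiction.

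\medskip\noindent\emph{Case 2: $\omega>0$.} We proceed in four steps.

\emph{Step 1: two tokens.} Let $x,y$ be tokens of any independent $r$-set with $\beta_{xy}>0$, and let $H$ be the complement of $G[R_{xy}]$. It is triangle-free. Any edge of $H$ can replace $x,y$, so by \eqref{tight} the $H$-neighborhood of every non-isolated vertex is a clique of $G$ of measure $\omega$. Let $C$ be the component of $H$ containing $xy$; it has finite diameter. The vertices outside $C$ are complete in $G$ to the clique $P(x)$. They span no edge of $H$, since that would give a clique of measure $2\omega$. So they form a clique of $G$, and hence a null set.

If $C$ were bipartite, it would have measure at most $2\omega<\mu(R_{xy})$. So $C$ has a shortest odd cycle, of finite length at least five. Every vertex has at most two $H$-neighbors on this cycle, so $5\omega\le2(2\omega+\beta_{xy})$. Thus $\beta_{xy}\ge\omega/2$.

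\emph{Step 2: three tokens.} Let $X$ be the set of vertices with no token outside $\{a,b,c\}$. Then $\alpha(G[X])=3$, and \eqref{tight} holds within $X$ for every independent triple. For $v\in R_{ab}$, let $f(v)=\mu(N(v)\cap N(c)\cap X)$. If $vv'$ is a non-edge in $R_{ab}$, then \eqref{tight} for $\{v,v',c\}$ shows that the non-neighbors of $v'$ in $X$ have measure $2\omega+f(v)$. So $f$ takes the same value at the two ends of any walk of length two in the complement of $G[R_{ab}]$. By Step 1, $f$ is constant on the component containing $ab$, and in particular $\beta_{ac}=\beta_{bc}$. By symmetry, $\beta_{ab}=\beta_{bc}=\beta_{ac}$; call this value $\beta$.

It also follows that almost every vertex of $X$ lies in an independent triple and has degree $\omega+2\beta$ in $X$. Delete the other vertices, and work in $X$ from now on. We have $\mu(X)=3\omega+3\beta$. By \eqref{tight} and regularity, a non-edge contained in an independent triple has codegree $\beta$. Any other non-edge dominates $X$, and so has codegree $\beta-\omega$. By \eqref{tight}, induced claws form a null set of quadruples.

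\emph{Step 3: near-cliques.} Call a set a \emph{near-clique} if almost all of its pairs are adjacent. We claim that near-cliques have measure at most $\omega$. Suppose that $S$ is a larger one. For a non-edge $e$ of $X$, let
\[\Phi(e)=\mu\{u\in S:e\subseteq N(u)\},\qquad\Psi(e)=\mu\{u'\in S:e\cap N[u']=\varnothing\}.\]
Since claws are null, $\Phi(e)\Psi(e)=0$ for almost every $e$. If $u\in S$ is typical, then $\Phi>0$ on almost every non-edge inside $N(u)$. If $u'\in S$ is typical, then $\Psi>0$ on almost every non-edge outside $N[u']$. Hence $N(u)\setminus N(u')$ is a near-clique for \emph{any} two typical vertices $u,u'\in S$. Since $\mu(S)>\omega$, we can choose them nonadjacent. Their codegree is then at most $\beta$, so $\mu(S)\le\beta$, and $N(u)\setminus N(u')$ has measure at least $\omega+\beta$. The same argument applied to this last near-clique gives $\omega+\beta\le\beta$, a contradiction.

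\emph{Step 4: a neighborhood.} Fix a typical vertex $v$. Let $\Gamma$ be its set of non-neighbors, and let $F$ be the complement of $G[N(v)]$. We have $\mu(\Gamma)=2\omega+\beta$. By Step 1, almost every $g\in\Gamma$ lies in an independent triple with $v$, and so has codegree $\beta$ with $v$.

For typical $y\in N(v)$, the sets $N(v)\setminus N(y)$ and $N(y)\setminus N(v)$ are near-cliques, because claws are null. They have the same measure $p(y)\le\omega$, which is the degree of $y$ in $F$. Counting edges between $N(v)$ and $\Gamma$ gives $\int_{N(v)}p=\beta(2\omega+\beta)$. For a typical edge $yz$ of $F$, we have $p(y)+p(z)<\mu(\Gamma)$, so $y$ and $z$ have a common non-neighbor. Their common non-neighbors therefore have measure $\omega$, and almost all of them lie in $\Gamma$. Hence
\begin{equation}\label{pp}
p(y)+p(z)\ge\omega+\beta,\qquad\text{and so}\qquad\beta\le\omega.
\end{equation}

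Suppose first that every odd cycle has density zero in $F$. For each $\varepsilon>0$, an $n$-vertex graph of sufficiently large odd girth becomes bipartite after deleting $\varepsilon n^2$ edges \cite{BESS}. Together with the graph removal lemma, this shows that $F$ is bipartite up to a null set of edges. So $N(v)$ is the union of two near-cliques, both of which may be taken to contain $\{p=0\}$. Thus $\omega+2\beta+\mu\{p=0\}\le2\omega$. By Step 1, $\beta=\omega/2$ and $p>0$ almost everywhere. By \eqref{pp}, $1/p(y)+1/p(z)\le3/\omega$ on almost every edge of $F$. Integrating over the edges of $F$ gives
\[2\omega=\mu(N(v))\le\frac3\omega\cdot\frac{\beta(2\omega+\beta)}2=\frac{15}8\omega,\]
a contradiction.

So let $\ell$ be the least odd length of a cycle with positive density in $F$. Then $\ell\ge5$, and a typical $\ell$-cycle $C$ of $F$ is induced. (The remaining argument is in the spirit of Ben Rebea's Lemma; see \cite{Fo}.) Say that $g\in\Gamma$ \emph{misses} an edge of $C$ if it is adjacent in $G$ to neither end. Each edge is missed by a set of measure $\omega$, and $\mu(\Gamma)\le3\omega$. So we can choose a typical $g$ that misses at least two edges.

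If $g$ has no neighbor on $C$, take a typical $t\in N(g)\cap N(v)$. Since claws are null, $t$ is adjacent to exactly one end of every edge of $C$, which is impossible as $\ell$ is odd. So $g$ has a neighbor $t$ on $C$. No such $t$ is adjacent in $G$ to both ends of a missed edge, again because claws are null. Hence the missed edges are precisely the two edges at distance one from $t$ along $C$. Since $\ell$ is odd, these two edges determine $t$. So $t$ is the only neighbor of $g$ on $C$, and $g$ misses $\ell-2\ge3$ edges, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{fractional}}

By linear programming duality, after passing to an induced subgraph, there are positive vertex weights $w$ and a random independent set $I$ with two properties: $I$ always has maximum weight, and it contains each vertex with probability $1/\chi_f(G)$. Scale the largest weight to one and pass to the limit. Then $I$ is almost surely finite. We have $\mathbb E|I\cap A|\le\mu(A)$ for every measurable $A$. Equality holds if $w>0$ on $A$, because $w(I)$ is bounded.

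The tokens of a heaviest vertex always have total weight at least one, so the essential supremum of $w$ is positive. Rescale it to one, and let $T=\{w=1\}$. We repeatedly use the inequality
\begin{equation}\label{opt}
w(J)\le w(I\cap N[J])\qquad\text{for every finite independent set }J.
\end{equation}

Let $s(v)$ be the probability that $v$ has exactly one token. If $w(v)>0$, then $v$ always has a token, so
\[s(v)\ge2-\mathbb E|I\cap N[v]|\ge2-D\ge\omega.\]
Call a set $A\subseteq\{w>0\}$ \emph{closed} if almost surely the following two conditions hold: $P(x)\cap A$ is null for each token $x\notin A$, and it has measure at most $\omega$ for each token $x\in A$. For closed $A$ we have $\int_As\le\omega\mu(A)$, so equality holds throughout. This has two consequences.
\begin{itemize}
\item[(C1)] Almost every $v\in A$ satisfies $\mathbb E|I\cap N[v]|=\mu(N[v])=D$, and almost surely has at most two tokens. In particular, a property of vertices that almost surely holds for the tokens of $v$ holds for almost every neighbor of $v$.
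\item[(C2)] Almost surely, $\mu(P(x)\cap A)=\omega$ for each token $x\in A$.
\end{itemize}
By \eqref{opt}, the set $A_\tau=\{w>\tau\}$ is closed for each $\tau\in[\frac12,1)$. It has positive measure by the choice of scaling.

We claim that either $G$ has a cluster, or
\begin{equation}\label{top}
\mu(T)>0,\text{ and almost every vertex of $T$ has almost all its neighbors in $T$.}
\end{equation}

Suppose that $\omega=0$. Almost every vertex of $A_\tau$ has exactly two tokens. If $x,y$ are the tokens of a subset of $A_\tau$ of positive measure, then that subset contains a non-edge, so $w(x)+w(y)>2\tau$. By (C1), almost every vertex of $A_\tau$ has almost all its neighbors in $A_{2\tau-1}$. Letting $\tau\to1$ gives $\mu(T)\ge D$ and \eqref{top}.

Now suppose that $\omega>0$. By (C2), for each token $x$ with $w(x)>\frac12$, the clique
\[K_x=\{v\in P(x):w(v)=w(x)\}\]
has measure $\omega$. Also $\mu(A_\tau)\ge\omega$ for all $\tau<1$, so $\mu(T)\ge\omega$.

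Let $x,y$ be tokens with $w(x)>\frac12$ and $w(y)<1$. By \eqref{opt}, the vertices of $T$ whose tokens are exactly $x,y$ form a clique together with $K_x$, so they form a null set. Therefore almost every vertex of $T$ either has all its tokens in $T$, or has exactly two tokens, both of weight $\frac12$. By (C1), almost every neighbor of a typical vertex of $T$ has weight $1$ or $\frac12$.

Let $d_T(v)=\mu(N(v)\cap T)$. Partition $\{w=\frac12\}$ into $B=\{d_T>0\}$ and $B'=\{d_T=0\}$. If $B$ is null then \eqref{top} holds, so assume that it is not. For a token $b\in B$, almost every vertex of $N(b)\cap T$ has one further token, of weight $\frac12$. By \eqref{opt}, these vertices form a clique together with $P(b)\cap\{w=\frac12\}$. Hence
\begin{equation}\label{half}
P(b)\cap B'=\varnothing\qquad\text{and}\qquad\mu(P(b)\cap B)\le\omega-d_T(b).
\end{equation}
For any token $x$ with $\frac12\le w(x)<1$, the set $P(x)\cap\{w\ge\frac12\}$ is a clique. If $w(x)>\frac12$, this clique contains $K_x$, so it meets $B\cup B'$ in a null set. Together with \eqref{half}, this shows that $B'$ is closed. By (C2), $P(x)\cap B$ is then null for each token $x\in B'$. So when a typical vertex of $B$ has a single token, that token lies in $T\cup B$, and
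\[\omega\mu(B)\le\int_Bs\le\int_Bd_T+\int_B(\omega-d_T)=\omega\mu(B).\]
Equality implies that, almost surely, almost every neighbor in $B$ of a token $x\in T$ lies in $P(x)$.

We may thus choose a typical $I$ and a token $x\in T$ such that $Q=P(x)\cap\{w=\frac12\}$ has positive measure and contains almost all of $N(x)\setminus T$. By \eqref{opt}, $Q$ is complete to $K_x$ and $\alpha(G[Q])\le2$. In particular, every clique in $Q$ is null. By \eqref{half}, $d_T\le\omega$ almost everywhere on $B$, so a typical vertex of $Q$ has almost no neighbors in $T\setminus K_x$.

Replace $x$ by two nonadjacent typical vertices of $Q$. This preserves the weight of $I$, so \eqref{opt} still holds. For each other token $z\in T$, the new set $P(z)$ contains almost all of $K_z$, and almost all vertices of $T$ whose tokens were $x$ and $z$. Since $P(z)\cap T$ is a clique, the latter vertices form a null set. So $N[x]=K_x\cup Q$ up to a null set, and this set has measure $D$. The non-neighbors of a vertex in $Q$ form a clique, and hence a null set. Internal subsets of $K_x$ and $Q$ of full measure now form a cluster of type (I). This proves the claim.

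Finally, assume \eqref{top}. By (C1) there is an internal set $W\subseteq T$ of full measure in $T$ such that $\mu(N[v]\cap W)=D$ for all $v\in W$. For a typical $I$, the tokens outside $W$ have a null set of neighbors in $W$; delete these neighbors from $W$. By \eqref{opt}, $\alpha(G[W])=|I\cap W|$. By (C1) and (C2), $2\mu(W)=|I\cap W|(D+\omega)$. Lemma~\ref{regular} completes the proof. \qed

\section{From Fractional Colorings to Colorings}\label{rounding section}

The main result of this section is the following.

\begin{thm}\label{rounding}
If $\chi_f(G)\le(1-\varepsilon)k$ for some fixed $\varepsilon>0$, then $\chi(G)\le(1-\varepsilon')k$ for some fixed $\varepsilon'>0$.
\end{thm}

Throughout the section we assume that $\chi_f(G)\le(1-\varepsilon)k$ and, for a contradiction, that $\chi(G)\ge k-o(n)$. Let $\gamma\to0$, and set $M=\lceil\gamma^{-2}\rceil$. We take $\gamma$ to decrease so slowly that $\chi(G)\ge k-o(\gamma n)$ and $4^M\le\log\log\log n$.

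\subsection{The First Colors}

We need the following standard fact about critical independent sets (see \cite{BT}), stated for the complement.

\begin{lemma}\label{core}
Every $P\subseteq V(G)$ has a subset $A=A(P)$ such that, for every clique $K\subseteq P$, we have $|K\setminus A|\le\omega-|A|$, and the vertices of $K\setminus A$ have distinct non-neighbors in $P$.
\end{lemma}

\begin{proof}
Choose $A$ maximal such that $\omega(G[P\setminus A])=\omega(G[P])-|A|$. The first assertion follows. For a clique $B\subseteq P\setminus A$, let $\overline N(B)$ be the set of vertices of $P\setminus A$ with a non-neighbor in $B$. If the second assertion fails, then by Hall's Theorem there is a minimal $B$ with $|\overline N(B)|<|B|$.

Let $C$ be a maximum clique of $P\setminus A$, and suppose that $B\not\subseteq C$. Then $\overline N(B\cap C)$ has size at least $|B\cap C|$ and is disjoint from $C$. So $|\overline N(B)\cap C|<|B\setminus C|$, and $(C\setminus\overline N(B))\cup B$ is a larger clique. Hence $B$ lies in every maximum clique of $P\setminus A$, contrary to the maximality of $A$.
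\end{proof}

Take a fractional coloring that covers each vertex exactly once. Splitting its sets into pieces of size at most $n^{0.1}$ adds weight $o(n)$. So, decreasing $\varepsilon$ and adding weight to the empty set, we may assume that $\varepsilon\le\frac13$, that all the sets have size at most $n^{0.1}$, and that the total weight is exactly $(1-\varepsilon)k$. Sample $\lfloor\gamma k\rfloor$ sets independently, in proportion to their weights, and let $Y$ be their union. Each vertex lies in $Y$ with the same probability $y=(1+o(1))\gamma/(1-\varepsilon)$.

Call a set \emph{simple} if it has the form
\[\{v:N(v)\cap I=\{x\}\}\cap N[z_1]\cap\dots\cap N[z_M]\qquad\text{with }|I|\le M.\]
There are $n^{O(M)}$ simple sets. By the bounded differences inequality and a union bound, we can fix $Y$ so that
\begin{equation}\label{conc}
\bigl||Z\cap Y|-y|Z|\bigr|\le n^{0.8}
\end{equation}
whenever $Z$ is $V(G)$, a closed neighborhood, or $A(P)$ for a simple set $P$.

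Let $G'=G-Y$ and $q=k-\lfloor\gamma k\rfloor-\lceil\varepsilon\gamma k/2\rceil$. Fix a partial $q$-coloring of $G'$ with as few uncolored vertices as possible, and call these vertices \emph{holes}. There are at least $n^{0.9}$ holes, as otherwise $\chi(G)\le k-\varepsilon\gamma k/2+n^{0.9}$. Put $\delta=\varepsilon c/10$ and $\omega'=(1-y)\omega+\delta yn$. By \eqref{conc} and $2k\ge D+\omega$, every vertex $v$ satisfies
\begin{equation}\label{slack}
2q-|N[v]\setminus Y|\ge(1-y)\omega+\bigl(y-\gamma-\tfrac{\varepsilon\gamma}2\bigr)(D+\omega)-o(\gamma n)\ge\omega'+1.2\,\delta yn.
\end{equation}

\subsection{Live Vertices and Blocks}

A \emph{unit} is a color class or a single hole, and $I(v)$ denotes the unit containing $v$. A class is \emph{small} if it has at most $M$ vertices. A \emph{move} on a set of units replaces the classes among them by the same number of disjoint independent subsets of the union of these units. Its \emph{cost} is the resulting increase in the number of holes. No move has negative cost, and moves on disjoint sets of units can be combined.

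An \emph{opening} is a move of cost at most one, with one of its new classes designated. Its \emph{slot} is the set of vertices of $G'$ outside its units that have no neighbor in the designated class. Let $R_j=n^{2^{-j}}$.

\begin{define}
A hole, or a vertex in a small class, is \emph{$j$-live} if the following holds. For every set of at most $R_j$ other units, there is a move of cost zero, on at most $10^j$ units and avoiding that set, that leaves the vertex uncolored. We call such a move a \emph{route}.

A subset $S$ of a small class is a \emph{$j$-block} if $|S|\le1$, or if for every set of at most $R_j$ units there is an opening, on at most $10^j$ units and avoiding that set, whose slot contains $S$.
\end{define}

Holes are $j$-live for every $j$. The set $L_j$ of $j$-live vertices and the family of $j$-blocks grow with $j$. So we can fix $j$ with $1\le j\le4^M$ such that passing from $j$ to $j+1$ adds only $O(2^{-M}n)$ vertices and blocks. Let $L=L_j$, and call its vertices \emph{live}.

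Whenever we combine several routes below, we choose them successively so as to avoid one another and the other units involved. This is possible because $10^{j+2}\le R_j$. In particular,
\begin{equation}\label{merge}
\text{\parbox{0.8\textwidth}{in the slot of an opening on at most $10^{j+1}$ units, any two live vertices from different units are adjacent.}}
\end{equation}
Indeed, otherwise we could route both and add them to the designated class, at negative total cost.

For a $j$-block $S$ in a class $I$, let $K(S)$ be the set of live vertices $v\notin I$ with $N(v)\cap I\subseteq S$. We can uncolor $S$ if it is a singleton, and otherwise move it into the designated class of a suitable opening. This gives an opening on at most $10^j+1$ units with designated class $I\setminus S$, avoiding any $R_j$ prescribed units other than $I$. By \eqref{merge}, vertices of $K(S)$ from different units are adjacent. Hence $K(S)$ meets at most $\omega$ units.

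For $v\in V(G')$, let $S(v)$ be the set of vertices $x$ in small classes such that $x$ is the only neighbor of $v$ in $I(x)$. A live vertex $v$ has a neighbor in every class other than its own, as otherwise we could route it and color it. Let $e(v)$ be the number of holes adjacent to $v$ plus $\sum_I\max\{|N(v)\cap I|-2,0\}$, where the sum is over classes. At most $n/M=o(\gamma n)$ classes are not small, so \eqref{slack} gives
\begin{equation}\label{out}
|S(v)|\ge\omega'+\delta yn+e(v)\qquad(v\in L).
\end{equation}

Draw an arc $v\to x$ whenever $v\in L$ and $x\in S(v)$. If $x$ has more than $MR_{j+1}$ in-neighbors, then it is $(j+1)$-live: route one of them and exchange it with $x$. In the same way, a vertex $x\notin L_1$ lies in $S(v)$ for at most $R_1$ holes $v$. Since there are at least $n^{0.9}$ holes, \eqref{out} gives $|L|\ge|L_1|\ge\delta yn$.

Call a pair of classes $(J,I)$ \emph{exceptional} if $I$ contains a $j$-block $S$ such that $K(S)\cap J$ is not a $(j+1)$-block, where $J$ is small. If a subset of $J$ equals $K(S)\cap J$ for $j$-blocks $S$ in more than $R_{j+1}$ different classes, then it is a $(j+1)$-block. So there are at most $n2^MR_{j+1}$ exceptional pairs. We now delete three kinds of arcs:
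\begin{itemize}
\item arcs into vertices outside $L$;
\item arcs into classes containing a $(j+1)$-block that is not a $j$-block;
\item arcs from $J$ to $I$, where $(J,I)$ is exceptional.
\end{itemize}
In total, $O(2^{-M}n^2)$ arcs are deleted. From now on, \emph{block} means $(j+1)$-block.

\subsection{Packings}

A \emph{packing} is a function $\theta:L\to[0,1]$ such that $\theta(S):=\sum_{x\in S\cap L}\theta(x)\le1$ for every block $S$. Its \emph{mass} is $|\theta|=\theta(L)$. Define
\[\A\theta(x)=\frac1\omega\sum_{v\to x}\theta(v).\]
If a block $S$ receives any arcs, then they come from $K(S)$, and so from at most $\omega$ units. Each unit contributes at most one to the sum. Hence $\A\theta$ is again a packing. Moreover,
\begin{equation}\label{mass}
\omega|\A\theta|\ge\sum_{v\in L}\theta(v)|S(v)|-O(2^{-M}n^2).
\end{equation}
Let $\theta_0$ be a packing of maximum mass. It is optimal on each class separately, and $|\theta_0|\ge|L|/M$. Call a class \emph{bad} if it contains a block $S$ with $\omega\A\theta_0(S)>\omega'$.

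\begin{lemma}\label{bad}
We have $\omega>\delta n$, and at least $\delta^2n/2$ classes are bad.
\end{lemma}

\begin{proof}
If $I$ is not bad, then the optimality of $\theta_0$ gives $\omega\A\theta_0(I)\le\omega'\theta_0(I)$. If $I$ is bad, then $\omega'<\omega$ and $\A\theta_0(I)\le\theta_0(I)$, so
\[\omega\A\theta_0(I)-\omega'\theta_0(I)\le(\omega-\omega')\A\theta_0(I)\le y\omega\A\theta_0(I)\le yn.\]
The last step holds because each vertex sends at most one arc to $I$. Summing over classes and using \eqref{out} and \eqref{mass}, we find that at least $\delta|\theta_0|/2$ classes are bad. In particular one is. Hence $\omega>\omega'$, which means $\omega>\delta n$, and also $|\theta_0|>\omega'\ge\delta n$.
\end{proof}

We now pass to the limit, with counting measure divided by $n$ on both vertices and units. Almost every class is finite. Note that $y\to0$, so $\omega'$ and $\omega$ have the same normalized limit.

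\begin{lemma}\label{live tight}
The following hold.
\begin{enumerate}
\item[(a)] Almost every $z\in L$ satisfies $\mu(S(z))=\omega$ and $e(z)=o(n)$. In particular, $z$ has at most two neighbors in almost every class, and any null set of units contains only a null part of $N(z)$.
\item[(b)] For almost every $x\in L$, the in-neighbors of $x$ form, up to a null set, a clique $K_x$ of measure $\omega$. The holes, and any null set of classes, contain only a null part of $L$.
\item[(c)] There is an internal set $L^*\subseteq L$ of full measure in $L$ such that no block contains two vertices of $L^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{out} and \eqref{mass}, $|\A\theta|\ge|\theta|-o(n)$ for every packing $\theta$. Let $\theta$ be the average of the first $N$ iterates of $\theta_0$ under $\A$, where $N\to\infty$ slowly. Then $|\theta|=|\theta_0|-o(n)$, and $\A\theta=\theta$ almost everywhere. Since $|\A\theta|\le|\theta_0|$, inequalities \eqref{out} and \eqref{mass} show that (a) holds for almost every $z$ with $\theta(z)>0$.

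Call a block $S$ \emph{full} if $\theta(S)=1$ in the limit. The packing $\theta$ is asymptotically optimal on almost every class. An optimal dual solution on a finite class is a fractional cover of its live vertices by blocks. By complementary slackness, every live vertex of a typical class lies in a full block.

Let $S$ be a full block in a typical class. Its in-neighbors have $\theta$-measure $\omega$, and $K(S)$ meets at most $\omega$ units. Therefore
\begin{equation}\label{full}
\text{$\theta$ vanishes almost everywhere on the vertices of $K(S)$ that send no arc to $S$,}
\end{equation}
and $\theta(K(S)\cap J)=1$ for almost every unit $J$ that meets $K(S)$. A vertex $z\in K(S)$ is adjacent to all of $K(S)$ outside its own unit. Applying (a) to a typical such $z$ with $\theta(z)>0$, we see that almost all of $K(S)$ lies in typical classes $J$ for which $S'=K(S)\cap J$ is a full block.

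Suppose that $|S'|\ge2$ for a set of such $J$ of positive measure. For a typical one, almost every $z\in K(S)$ with $\theta(z)>0$ is adjacent to all of $S'$ and has at most two neighbors in $J$. So $z$ lies in $K(S')$ and sends no arc to $S'$. This contradicts \eqref{full} for $S'$. Hence $S'$ is almost always a singleton, and $\theta=1$ almost everywhere on $K(S)$.

A null set of classes receives a null set of arcs, so almost every arc starts at a vertex with $\theta=1$. Almost every live vertex sends a set of arcs of positive measure. Thus $\theta=1$ almost everywhere on $L$, which proves (a), and also (c) with $L^*=\{\theta>2/3\}$. Finally, $\A\theta=1$ almost everywhere on $L$. So almost every live vertex has in-degree $\omega$, and its in-neighbors lie, up to a null set, in distinct units. A hole has no in-neighbors, and a class contains only boundedly many vertices of in-degree $\omega$. This proves (b).
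\end{proof}

We take each $K_x$ to consist of typical live vertices.

\begin{lemma}\label{overfull}
There is a set $\mathcal N$ of at most $R_j/2$ units such that, for every opening on at most $10^{j+1}$ units that avoids $\mathcal N$, the live vertices in its slot have measure at most $\omega$.
\end{lemma}

\begin{proof}
Take a maximal family of openings on pairwise disjoint sets of at most $10^{j+1}$ units, each with at least $\omega+n/M$ vertices of $L^*$ in its slot. By \eqref{merge}, each of these slots contains at least $n/M$ pairs of vertices of $L^*$ that share a class. There are at most $nM$ such pairs. None is a block, so each lies in at most $R_{j+1}$ of the slots. The family therefore has at most $M^2R_{j+1}$ members. Let $\mathcal N$ be the set of their units.
\end{proof}

From now on, all routes are also chosen to avoid $\mathcal N$. Next we show that bad classes force non-edges. This is the only place where we use simple sets.

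\begin{lemma}\label{partners}
There is a set of pairs $(x,u')\in L\times V(G')$ of positive measure such that $x\in S(u')$, the vertex $u'$ is adjacent to almost all of $K_x$, and $u'$ has a non-neighbor $u=u(x,u')\in K_x$. For each $x$, the map $u'\mapsto u$ is injective.
\end{lemma}

\begin{proof}
Let $I$ be a typical bad class. By Lemma~\ref{live tight}(c), the block witnessing that $I$ is bad has only one live vertex $x$. The in-neighbors of $x$ meet more than $\omega'$ units, so they contain a clique $K$ with $|K|>\omega'$. It coincides with $K_x$ up to a null set.

Choose $z_1,\dots,z_M\in K$ independently at random, and let $P$ be the simple set defined by $I,x,z_1,\dots,z_M$. Then $K\subseteq P$. A vertex with at least $n/\sqrt M$ non-neighbors in $K$ lies in $P$ with probability $o(1)$. So we may assume that almost every vertex of $P$ is adjacent to almost all of $K$.

Let $A=A(P)$. Since $K$ avoids $Y$, Lemma~\ref{core} and \eqref{conc} give
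\[\omega'<|K|\le\omega-|A\cap Y|\le\omega-y|A|+n^{0.8}.\]
Thus $|A|\le\omega-\delta n+o(n)$, and $|K\setminus A|\ge\delta n-o(n)$. By Lemma~\ref{core}, the vertices of $K\setminus A$ have distinct non-neighbors $u'$ in $P$. Only $o(n)$ of these lie in $Y$. Lemma~\ref{bad} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{rounding}}

Consider the pairs given by Lemma~\ref{partners}. We call $x$, together with $u=u(x,u')$, an \emph{option} for $u'$. By Lemma~\ref{live tight} and injectivity, for any null set of units, almost every pair has $I(x)$, $I(u)$ and $I(u')$ outside that set. Also, for almost every pair, $J=I(u')$ is a finite class in which almost every $z\in K_x$ has at most two neighbors. We consider only typical pairs.

Suppose that $u\in J$. Moving $u$ and $u'$ to $I(x)$ and uncoloring $x$ is an opening with designated class $J\setminus\{u,u'\}$. Its slot contains almost all of the disjoint sets $K_u$ and $K_x$, contrary to Lemma~\ref{overfull}. So $u\notin J$, and then $u'\notin L$ by \eqref{merge}.

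We can \emph{free} $u'$ as follows: route $u$, put $u$ and $u'$ in $I(x)$, and uncolor $x$. This move has cost zero and removes $u'$ from $J$. If a typical $z\in K_x$ had no other neighbor in $J$, we could then route $z$ and color it, at negative cost. So there is a vertex $b\in J\setminus\{u'\}$ such that
\[Z=\{z\in L:N(z)\cap J=\{u',b\}\}\]
has positive measure. By Fubini's Theorem, a set of classes $J$ of positive measure contain such a pair $(u',b)$ in which $u'$ has a set of options of positive measure. Keep one pair from each of these classes, and call it a \emph{link}.

Freeing $u'$ and uncoloring $b$ is an opening. If $b$ were a typical live vertex, its slot would contain almost all of the disjoint sets $Z$ and $K_b$, contrary to Lemma~\ref{overfull}. So $b\notin L$ for almost every link. On the other hand, we can \emph{release} $b$ at cost zero: free $u'$, route some $z\in Z$, and exchange $z$ with $b$. Hence $b$ has a neighbor in every class not used by this move. As in \eqref{out}, $\mu(S(b))\ge\omega$.

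Every set of links of positive measure contains a subset of positive measure, with one option chosen for each link, in which all the classes $J,I(u),I(x)$ are distinct. Indeed, the classes of a maximal such subfamily cannot form a null set, because almost every link has an option avoiding any given null set. We call such a subfamily \emph{disjoint}.

Let $x^*$ be a vertex that lies in $S(b)$ for a set of links of positive measure. A disjoint subfamily of these links shows that $x^*$ is $(j+1)$-live. So, ignoring a null set, we may assume that $x^*$ is a typical live vertex. Discard any link of the subfamily that uses $I(x^*)$. The remaining vertices $b$ are pairwise adjacent, as otherwise we could release two of them and put them in place of $x^*$. This holds for every disjoint subfamily, and $K_{x^*}$ is a clique of measure $\omega$. Hence the links for which $b$ is complete to $K_{x^*}$ form a null set. By Fubini's Theorem, we can fix a typical link such that, for almost every $x^*\in S(b)$, the vertex $b$ has a non-neighbor $w\in K_{x^*}$.

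Fix such a pair $x^*,w$, and take a typical option $(x,u)$ for $u'$. In particular $w\notin I(x)$, and $I(x^*)$ is distinct from $I(x)$ and $I(u)$. We claim that $w=u$. Otherwise one of the following cases occurs.
\begin{itemize}
\item \emph{$w\notin J\cup I(u)$.} Release $b$, route $w$, and put $b,w$ in place of $x^*$. This has negative cost.
\item \emph{$w\in J$.} Free $u'$, and move $b,w$ in place of $x^*$. This is an opening with designated class $J\setminus\{u',b,w\}$. Its slot contains almost all of the disjoint sets $Z$ and $K_w$.
\item \emph{$w\in I(u)\setminus\{u\}$.} Move $u,u'$ in place of $x$, move $b,w$ in place of $x^*$, and route some $z\in Z$ and put it in $J$. This is an opening with designated class $I(u)\setminus\{u,w\}$. Its slot contains almost all of the disjoint sets $K_u$ and $K_w$.
\end{itemize}
The last two cases contradict Lemma~\ref{overfull}, so the claim holds.

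It follows that almost all options for $u'$ use the same typical live vertex $u$, that $u$ is not adjacent to $b$, and that almost all of $S(b)$ lies in $S(u)$. Since $\mu(S(b))\ge\omega=\mu(S(u))$, the sets $S(b)$ and $S(u)$ agree up to a null set. The options form a subset of $S(u)$ of positive measure, so some option $x$ lies in $S(b)$.

Now $\{u,u',b\}$ is independent, and $x$ is the only neighbor in $I(x)$ of each of its members. Route $u$, and put $u,u',b$ in place of $x$. This has cost zero. Then route some $z\in Z$ and put it in $J$. The total cost is negative, which is the desired contradiction. \qed

\section{Coloring Clusters}\label{cluster section}

In this section we color a cluster exactly, while reserving color classes for the few outside vertices with many neighbors in it. Let $X$ be a cluster. Let $\eta\to0$, with $\eta\ge n^{-1/2}$, be such that $\eta n$ bounds the error terms in the definition of $X$, and let $\xi=\eta^{1/4}$. Let $X^+$ be the set of vertices with at least $D-\xi n$ neighbors in $X$. Each vertex of $X$ has at most $\eta n$ neighbors outside $X$, so $X\subseteq X^+$ and $|X^+\setminus X|=O(\eta n)$.

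\begin{lemma}\label{cluster}
Let $Z_1,\dots,Z_m\subseteq X$, where $m=O(\sqrt\eta\,n)$ and $|X\setminus Z_i|\le D-\xi n/2$ for each $i$. Then $X^+$ can be partitioned into at most $k$ independent sets of size at most three, among which there are distinct sets $P_1,\dots,P_m$ with $P_i\subseteq Z_i$.
\end{lemma}

Besides the Tutte--Berge formula, we use two classical results; see \cite{LP}. Erd\H os and Gallai \cite{EG} proved that a graph with vertex cover number at least $t$ has an induced subgraph on at most $2t$ vertices with vertex cover number at least $t$. Kotzig proved that if a nonempty graph has a unique perfect matching, then some edge of that matching is a bridge. The latter has the following consequence.

\begin{lemma}\label{unique}
A graph on $2p\ge2$ vertices with a unique perfect matching has an independent set of size at least $(p+1)/2$.
\end{lemma}

\begin{proof}
We use induction on $p$. Let $ab$ be a bridge in the matching. Deleting $a$ and $b$ leaves two graphs with unique perfect matchings and no edges between them, such that $b$ has no neighbor in the first and $a$ has none in the second. If both are nonempty, combine their independent sets. If one is empty, add $a$ or $b$ to an independent set of the other.
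\end{proof}

\begin{proof}[Proof of Lemma~\ref{cluster}]
Let $H$ be the complement of $G[X^+]$, let $N=|X^+|$, and let $s=N-D$. Then $\alpha(H)\le\omega$, and all degrees in $H$ lie between $s$ and $s+\xi n$. Every triangle of $H$ meets $X^+\setminus X$. A partition of $H$ into $\tau$ triangles, $\sigma$ single vertices and some edges has $(N+\sigma-\tau)/2$ parts. So it has at most $k$ parts if
\begin{equation}\label{goal}
\sigma-\tau\le\omega-s+1.
\end{equation}
In the rest of the proof, adjacency refers to $H$.

\medskip\noindent\emph{Type (I).} Here $|s|=O(\eta n)$ and $\Delta(H)=o(n)$. If $H$ has $\max\{s,0\}$ disjoint triangles, take that many, together with a maximum matching of the rest. Then $\sigma\le\omega$, and \eqref{goal} holds.

Otherwise take a maximal family of $\tau<s$ disjoint triangles, with vertex set $T$, and a maximum matching of $H-T$. By the Tutte--Berge formula, there is a set $A$ such that $H-T-A$ has $\sigma+|A|$ odd components. In particular $|A|\le N/2$. Since $\Delta(H)=o(N)$, some vertex $v\notin T\cup A$ has at most $\tau$ neighbors in $T$. Its neighbors in its own component of $H-T-A$ are independent, and there are at least $s-\tau-|A|$ of them. Adding one vertex from every other component gives
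\[\omega\ge(s-\tau-|A|)+(\sigma+|A|-1),\]
which is \eqref{goal}.

In both cases the single vertices are independent and $\tau=O(\eta n)$. The neighbors of $K$ lie in $X^+\setminus X$. Hence all but $O(\eta n)$ vertices of $K$ are single, and all but $O(\eta n)$ vertices of $Q$ are matched within $Q$. We choose the sets $P_i$ in turn, noting that $|Z_i|\ge\xi n/3$. If $|Z_i\cap K|\ge\xi n/6$, take an unused single vertex in $Z_i$.

Otherwise at least $\xi n/20$ unused matching edges inside $Q$ meet $Z_i$. If one lies in $Z_i$, take it. If not, let $U$ be the set of their ends in $Z_i$ and $U'$ the set of their other ends. Consider the graph formed by these matching edges, $H[U]$ and $H[U']$. An independent set in it has at most $2\omega(G[Q])\le2\eta n$ vertices. By Lemma~\ref{unique}, it has a second perfect matching, which must use an edge inside $U$. Switch to this matching, and let $P_i$ be that edge.

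\medskip\noindent\emph{Type (II).} Here $s=\omega+O(\eta n)$. All degrees are $\omega+o(n)$, and they are at most $(\frac12-\delta_0)N$ for some fixed $\delta_0>0$.

We first find $t=s-\omega$ disjoint triangles, assuming that $t>0$. Every neighborhood has vertex cover number at least $t$. For each $v$, choose $W_v\subseteq N_H(v)$ of size at most $2t$ with vertex cover number at least $t$. Let $\rho(z)$ be the proportion of vertices $v$ with $z\in W_v$. Then $\rho(z)\le\frac12-\delta_0$ and $\sum_z\rho(z)\le2t$, so all but $o(n)$ vertices have $\rho\le\delta_0$.

Suppose that we have fewer than $t$ disjoint triangles, each containing a vertex with $\rho\le\delta_0$, and let $T$ be their vertex set. The average of $|W_v\cap T|$ is $\sum_{z\in T}\rho(z)\le(1-\delta_0)t$. So at least $\delta_0N$ vertices $v$ satisfy $|W_v\cap T|<t$. Choose one with $v\notin T$ and $\rho(v)\le\delta_0$. Then $W_v\setminus T$ contains an edge, which forms a further triangle with $v$. Continuing, we obtain $t$ triangles.

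Extend these to a maximal family of disjoint triangles; it has $O(\eta n)$ members. Since $|Z_i|\ge\omega+\xi n/3$, we can then greedily choose disjoint edges $P_i\subseteq Z_i$ avoiding the triangles. The remaining graph $H'$ is triangle-free, and all its degrees are $\omega+o(n)$. To prove \eqref{goal}, it suffices to show that $H'$ has a matching missing at most one vertex.

If it does not, there is a set $A$ such that $H'-A$ has at least $|A|+2$ odd components. Each component has independence number at least $\omega-|A|-o(n)$, and these independence numbers sum to at most $\omega$. Considering two components gives $|A|>\omega/3$. Considering all of them then gives $|A|=\omega-o(n)$. So $\omega-o(n)$ odd components have independence number one, and these are single vertices. They account for all but $o(n^2)$ of the edges meeting $A$. There are $N-2\omega-o(n)=\Omega(n)$ other vertices outside $A$, so one of them has only $o(n)$ neighbors in $A$. Its neighbors outside $A$, together with the single vertices, form an independent set of size $2\omega-o(n)$. This is a contradiction.
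\end{proof}

\section{Proofs of Theorems~\ref{main} and \ref{stability}}\label{final section}

We can now prove the two theorems stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{stability}]
Suppose not, and take a sequence of counterexamples with $n\to\infty$ and $\varepsilon\to0$. Let $D=\Delta(G)+1$ and $\omega=\omega(G)$. Then $\chi(G)\ge(1-o(1))k$, so $\chi_f(G)\ge(1-o(1))k$ by Theorem~\ref{rounding}. By Theorem~\ref{fractional}, $G$ has a cluster, and this cluster induces the required subgraph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose not, and take a sequence of counterexamples with $n\to\infty$. Let $D=\Delta(G)+1$ and $\omega=\omega(G)$. Choose as many disjoint clusters $X_1,\dots,X_r$ as possible; their number is at most $1/c$. The rest of the graph has no cluster. By Theorems~\ref{fractional} and \ref{rounding}, it is $(1-\varepsilon)k$-colorable for some fixed $\varepsilon>0$.

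Choose $\eta$ and $\xi$ as in Section~\ref{cluster section}, for all the clusters at once. The sets $X_i^+$ are disjoint. Let $E$ be the set of vertices outside $\bigcup_iX_i^+$ that have at least $\sqrt\eta\,n$ neighbors in some $X_i$. Then $|E|=O(\sqrt\eta\,n)$.

Color the vertices outside $E\cup\bigcup_iX_i^+$ with at most $(1-\varepsilon)k$ colors, and split the color classes into sets of size at most $\eta^{-1/4}$. This uses $o(n)$ extra colors, and each resulting class has $o(n)$ neighbors in each $X_i^+$. Give each vertex of $E$ a new color of its own, and call these colors \emph{special}. So far we have used fewer than $k$ colors.

We extend the coloring to $X_1^+,\dots,X_r^+$ in turn, from the same set of $k$ colors. In each $X_i^+$ we use every color on at most three vertices, and we use the special colors only on $X_i$. For a special color, let $Z$ be the set of vertices of $X_i$ with no neighbor of that color so far. The vertex of $E$ with this color has fewer than $D-\xi n$ neighbors in $X_i$, and the earlier clusters exclude at most $3r\eta n$ further vertices. So $|X_i\setminus Z|\le D-\xi n/2$.

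Apply Lemma~\ref{cluster} to these sets $Z$, and give each special color to its designated part. Add empty parts so that there are exactly $k$ parts. Each remaining part has $o(n)$ colored neighbors outside $X_i^+$, so it can receive all but $o(n)$ of the remaining colors. Each remaining color appears in the neighborhoods of only $o(n)$ vertices of $X_i^+$, so it can be given to all but $o(n)$ of the remaining parts. By Hall's Theorem, the remaining parts can be given distinct colors. This produces a $k$-coloring of $G$, a contradiction.
\end{proof}

\end{document}
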